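\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Homeomorphisms of the Enriques surface]{Homeomorphisms of the Enriques surface and the real Bauer--Furuta invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which homeomorphisms of the Enriques surface are homotopic to diffeomorphisms. The homotopy classes of Torelli homeomorphisms form a group of order $2^{13}$. Those that contain a diffeomorphism form a subgroup of index two, generated by squares of twists along embedded projective planes. The obstruction comes from comparing orientations of the real Bauer--Furuta map.
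\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed smooth $4$-manifold. We call a homeomorphism of $M$ a \emph{Torelli homeomorphism} if, after an isotopy that makes it preserve a base point, it induces the identity on $\pi_1$ and $\pi_2$. If $M$ is simply connected, such a map is topologically isotopic to the identity \cite{FQ}, so the question whether a homeomorphism is homotopic to a diffeomorphism concerns only the intersection form. For the $K3$ surface it was answered by Matumoto \cite{Mat}, Borcea \cite{Bor} and Donaldson \cite{Don}: the map must preserve the orientation of $H^+$, and this suffices.

If $M$ is not simply connected, the action on homology is only part of the answer. L\"onne \cite{Lon} found which isometries of $H_2/\mathrm{torsion}$ come from diffeomorphisms of elliptic surfaces. Galvin \cite{Gal} used the Casson--Sullivan invariant to produce homeomorphisms that are homotopic to the identity but not pseudo-isotopic to diffeomorphisms. Recently Cha \cite[Theorem F and Corollary G]{Cha} constructed stably smoothable Torelli homeomorphisms that are not homotopic to the identity, on complex surfaces with cyclic fundamental group of even order. He asked whether they are homotopic to diffeomorphisms, and he singled out the Enriques surface.

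In this paper we decide this question for every homeomorphism of the Enriques surface $E$. The diffeomorphisms that we need are the \emph{projective twists} $\tau$ along embedded copies of $\RP^2$, recalled in Section \ref{sec:enriques}. We first state the consequences for Torelli homeomorphisms.

\begin{theorem}\label{torelli}
Let $\mathcal T$ be the group of homotopy classes of Torelli homeomorphisms of $E$.
\begin{enumerate}
\item The square $\tau^2$ of a projective twist is a Torelli diffeomorphism, and it has order $4$ in $\mathcal T$.
\item The group $\mathcal T$ has order $2^{13}$. The classes that contain a diffeomorphism form a subgroup of index two, generated by squares of projective twists.
\item A Torelli homeomorphism that is the identity near a loop generating $\pi_1(E)$ is homotopic to a diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{nonsmooth}
There is a Torelli homeomorphism of $E$ that has vanishing Casson--Sullivan invariant and is not homotopic to any diffeomorphism.
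\end{theorem}

A homeomorphism with vanishing Casson--Sullivan invariant is stably pseudo-isotopic to a diffeomorphism \cite[Section 8.6]{FQ}. Thus both answers occur among stably smoothable Torelli homeomorphisms. The lift of $\tau^2$ to the $K3$ cover is smoothly isotopic to the identity, so Theorem \ref{torelli} says nothing about the smooth Torelli group of the $K3$ surface. That group is nontrivial by work of Kang--Park--Taniguchi \cite{KPT}.

Both theorems come from a criterion that involves three $\Z/2$-valued characters. Let $X\to E$ be the $K3$ cover and $\iota$ its deck transformation. The $(+1)$- and $(-1)$-eigenspaces of $\iota$ on $H^2(X;\R)$ have signatures $(1,9)$ and $(2,10)$. For a homeomorphism $f$ of $E$, put $o_\pm(f)=0$ if a lift of $f$ preserves the orientation of maximal positive subspaces of the $(\pm1)$-eigenspace, and $o_\pm(f)=1$ otherwise. This does not depend on the lift. Next, let $T_f$ be the mapping torus. Let $t\in H^1(T_f;\Z/2)$ be pulled back from the generator of the circle, and let $x\in H^1(T_f;\Z/2)$ be a class that is nonzero on the fiber. Then there is a unique $\eps(f)\in\Z/2$ with
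\[
w_2(T_f)=x^2+\eps(f)\,xt .
\]

\begin{theorem}\label{main}
A homeomorphism $f$ of the Enriques surface is homotopic to a diffeomorphism if and only if
\[
o_+(f)=o_-(f)=\eps(f).
\]
\end{theorem}

The first equality is Donaldson's condition for the $K3$ cover. To get the second, we show that exchanging the two spin lifts of $\iota$ changes the sign of the degree of the real Bauer--Furuta map. For the converse, we bound $\mathcal T$ from above by obstruction theory, working over the Postnikov $2$-type as in Hambleton--Kreck \cite{HK}, and we show that projective twists attain the bound. The last class is detected by pulling the mapping torus of $\tau^2$ back along the double cover of the circle and recording the change of framing. This way of treating a square was used for boundary Dehn twists by Miyazawa \cite{Miy24}. Spin lifts and the framings they induce on the Dirac index were used by Kronheimer--Mrowka \cite{KM}.

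Our results concern homotopy, not isotopy, and we do not treat the other surfaces in \cite{Cha}. For the particular homeomorphism of $E$ built there, Theorem \ref{main} reduces the question to the value of $\eps$, which we have not computed.

\section{Review of the Enriques surface and the real Bauer--Furuta invariant}

\subsection{The lattice and the projective twists}\label{sec:enriques}
We refer to \cite[Chapter VIII]{BHPV} for the facts about $K3$ and Enriques surfaces used here. We fix the following notation.
\begin{itemize}
\item $\pi=\pi_1(E)=\Z/2$, and $\lambda$ is the nontrivial real line bundle on $E$. The canonical bundle is $\lambda\otimes\C$, so $w_2(E)=w_1(\lambda)^2\neq0$. Every homeomorphism of $E$ preserves the orientation, because the signature is $-8$.
\item $\Lambda=H^2(X;\Z)\cong H_2(X;\Z)=\pi_2(E)$. There is an orthogonal splitting
\[
\Lambda=U\oplus\Lambda_0\oplus\Lambda_0,\qquad \Lambda_0=U\oplus E_8(-1),
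\]
in which $\iota$ is $-1$ on the first summand and exchanges the other two.
\item $u,v$ is a basis of the first summand with $u\cdot u=v\cdot v=0$ and $u\cdot v=1$, and $y_1,\dots,y_{10}$ is a basis of the first copy of $\Lambda_0$.
\item The invariant and anti-invariant lattices are $\Lambda^+\cong\Lambda_0(2)$ and $\Lambda^-\cong U\oplus\Lambda_0(2)$.
\end{itemize}
The next statement is a standard consequence of the Torelli theorem. We include the argument.

\begin{proposition}\label{realize}
Let $g$ be an isometry of $\Lambda$ that commutes with $\iota$ and satisfies $o_+(g)=o_-(g)$. Then $g$ is induced by a lift of a diffeomorphism of $E$.
\end{proposition}
\begin{proof}
All Enriques surfaces are diffeomorphic, so we may assume $\mathrm{Pic}(X)=\Lambda^+$. This lattice has no $(-2)$-vectors. Hence the K\"ahler cone meets $\Lambda^+\otimes\R$ in a component $C$ of the positive cone. Fix an ample class $h$ and let $\Omega$ be the period of $X$.

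The period domain of $\Lambda^-$ has two components, exchanged by complex conjugation. From the component containing $\Omega$, remove the hyperplanes orthogonal to the $(-2)$-vectors of $h^\perp\subset\Lambda$. These form a locally finite union of proper complex subvarieties, so the remainder $D$ is connected. Over $D$ there is a family of marked $K3$ surfaces on which $h$ is ample, and the Torelli theorem gives a fiberwise involution inducing $\iota$. Therefore each fiber is equivariantly diffeomorphic to $X$, compatibly with the markings.

If $o_\pm(g)=0$, let $X'$ be the fiber over $g\Omega\in D$. Then $g$ is a Hodge isometry from $X$ to $X'$ that preserves $C$, so it is induced by an isomorphism $X\to X'$. This isomorphism commutes with the involutions, since automorphisms of a $K3$ surface act faithfully on cohomology. Composing with the diffeomorphism $X'\to X$ proves the claim. If $o_\pm(g)=1$, apply the same argument to the conjugate complex structure on $X$, whose period is $\bar\Omega$ and whose cone is $-C$, and to the fiber over $g\bar\Omega\in D$.
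\end{proof}

For small $s\in\C$, put
\[
Q_s=\{z\in\C^3\mid z_1^2+z_2^2+z_3^2=s,\ |z|\le1\}.
\]
For $s\ne0$ this is a disc bundle of $T^*S^2$. The boundaries of the $Q_s$ form an $O(3)$-equivariantly trivial family over a disc. The monodromy around $s=0$ is the Dehn twist along the zero section. It commutes with $z\mapsto-z$, so it descends to a diffeomorphism of $Q_s/\pm1$, a disc bundle of $T^*\RP^2$, which is the identity near the boundary (compare \cite{Sei}).

Consider an orientation-preserving embedding of $Q_s/\pm1$ in $E$ that induces an isomorphism on $\pi_1$. Extension by the identity gives the \emph{projective twist} $\tau$. We write $P\subset E$ for the zero section and $S\in\Lambda^-$ for the class of the sphere covering $P$. Then $S\cdot S=-2$, and one lift of $\tau$ acts on $\Lambda$ as the reflection in $S$. In particular $\tau^2$ is Torelli.

Such embeddings exist. Indeed, $X$ can be taken to be a double cover of $\mathbb P^1\times\mathbb P^1$, branched along a $(4,4)$-curve that is invariant under an involution and misses its four fixed points. When the curve acquires a node at one of the fixed points, the equivariant Morse lemma gives the local model above, with $\iota(z)=-z$.

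Write $S=au+bv+n$ with $n\in\Lambda_0(2)$. Since $n\cdot n\equiv0\bmod 4$ and $2ab+n\cdot n=-2$, we have
\begin{equation}\label{odd}
a\equiv b\equiv 1 \pmod 2 .
\end{equation}

\subsection{The real Bauer--Furuta invariant}
We recall the degree of the real Bauer--Furuta map; see \cite{BF,TW,Nak,Miy23}. Choose an $\iota$-invariant metric on $X$ and use the unique spin structure. As $E$ is not spin, the two spin lifts $\pm\tilde\iota$ of $\iota$ have square $-1$. Let $j$ be the quaternionic structure on spinors. Define an involution $I$ by $j\tilde\iota$ on spinors, where it is antilinear, and by $-\iota^*$ on imaginary forms.

The Seiberg--Witten map, in Coulomb gauge, commutes with $I$. We restrict it to the $I$-fixed parts. The Dirac operator then has real index $-\sigma(X)/8=2$. The operator $d^+$ is injective, and its cokernel is the $2$-dimensional space $H^+_-$ of anti-invariant self-dual harmonic forms. So finite-dimensional approximation gives a stable map between spheres of equal dimension.

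To define its degree we must orient the Dirac index and $H^+_-$. The map $\tilde\iota$ commutes with $I$ and with the Dirac operator. It is therefore a complex structure on the $I$-fixed spinors, for which the Dirac operator is complex linear of complex index $1$. We use the resulting orientation. Given an orientation $o$ of $H^+_-$, we obtain an integer
\[
\deg(\tilde\iota,o),
\]
which is independent of the invariant metric. It is the signed count of the points in a regular fiber of the restricted map.

The nonvanishing in the next lemma corresponds to the nonvanishing of the $\mathrm{Pin}^-(2)$-monopole invariant of $E$, due to Nakamura \cite{Nak}.

\begin{lemma}\label{degree}
We have $\deg(\tilde\iota,o)=\pm2$, and
\[
\deg(-\tilde\iota,o)=\deg(\tilde\iota,-o)=-\deg(\tilde\iota,o).
\]
\end{lemma}
\begin{proof}
Use the pullback of a Ricci-flat K\"ahler metric on $E$. The real part of the holomorphic $2$-form is anti-invariant. Up to scale it is the K\"ahler form of another complex structure, compatible with the same metric and with trivial canonical bundle. Perturb the equations by this form. By the computation for K\"ahler surfaces \cite[Chapter 7]{Mor}, there is exactly one solution up to gauge, and it is irreducible and nondegenerate.

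In Coulomb gauge the solutions form one orbit of the constant gauge group $U(1)$. The involution $I$ acts on this circle as a reflection, so it has two fixed points. They are regular points of the restricted map. They are exchanged by $-1\in U(1)$, which preserves the orientation because the real Dirac index is even. Hence the degree is $\pm2$.

Replacing $\tilde\iota$ by $-\tilde\iota$ replaces $I$ by $-I$ on spinors. Multiplication of spinors by $i$ identifies the two restricted Seiberg--Witten maps. It commutes with $\tilde\iota$, so it is conjugate linear from the complex structure $\tilde\iota$ to the complex structure $-\tilde\iota$. The complex index is odd, so it reverses the orientation of the Dirac index. The dependence on $o$ is clear.
\end{proof}

\section{Invariants of mapping tori and their calculation}
In this section we study the character $\eps$ and a second invariant $q$, which is defined for Torelli homeomorphisms. We also write $\lambda$ for the real line bundle on a mapping torus with $w_1(\lambda)=x$.

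\subsection{The character $\eps$}
By the Wang sequence, the kernel of $H^2(T_f;\Z/2)\to H^2(E;\Z/2)$ is $\{0,xt\}$, with $xt\neq 0$. So $\eps(f)$ is well defined, and it is unchanged when $x$ is replaced by $x+t$. Stiefel--Whitney classes of manifolds are homotopy invariant, so $\eps(f)$ depends only on the homotopy class of $f$. For an $E$-bundle over a pair of pants, $w_2-x^2$ defines a class in the first cohomology of the base. Hence $\eps$ is a homomorphism.

\begin{lemma}\label{loop}
If $f$ is the identity near a loop $\gamma$ generating $\pi$, then $\eps(f)=0$.
\end{lemma}
\begin{proof}
The torus $\gamma\times S^1\subset T_f$ has a product neighborhood. On this torus $w_2(T_f)$ and $x^2$ vanish, and $xt$ does not.
\end{proof}

\begin{proposition}\label{constraint}
Every diffeomorphism $f$ of $E$ satisfies $o_+(f)=o_-(f)=\eps(f)$.
\end{proposition}
\begin{proof}
Let $\tilde f$ be a lift of $f$ to $X$. By \cite{Don}, $\tilde f$ preserves the orientation of $H^+(X)$, so $o_+(f)=o_-(f)$.

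Let $F$ be a spin lift of $\tilde f$. Then $F\tilde\iota F^{-1}=\pm\tilde\iota$. The two spin structures on the mapping torus of $\tilde f$ are the mapping tori of $\pm F$. So the sign is $+$ exactly when $\iota$ lifts to an automorphism with square $-1$ of one of them. Such a lift amounts to a spin structure on $TT_f\oplus\lambda\oplus\lambda$, because the lifts of $-1\in SO(2)$ to $\mathrm{Spin}(2)$ also have square $-1$. That bundle is spin exactly when $w_2(T_f)=x^2$. Thus
\[
F\tilde\iota F^{-1}=(-1)^{\eps(f)}\tilde\iota .
\]
Transporting the Seiberg--Witten map by $F$ and applying Lemma \ref{degree}, we get
\[
\deg(\tilde\iota,o)=\deg\bigl((-1)^{\eps(f)}\tilde\iota,\,(-1)^{o_-(f)}o\bigr)
=(-1)^{\eps(f)+o_-(f)}\deg(\tilde\iota,o).
\]
The degree is nonzero, so $\eps(f)=o_-(f)$.
\end{proof}

\subsection{The invariant $q$}
Let $p\colon\tilde T\to T$ be a double cover with deck transformation $\iota$, class $x$ and line bundle $\lambda$. For $y\in H^2(\tilde T;\Z)$, let $L_y$ be the line bundle with first Chern class $y$, and put $V_y=p_*L_y$. This is a complex bundle of rank two, with $p^*V_y=L_y\oplus\iota^*L_y$. We use the following formulas \cite{FM}, in which $p_!$ is the transfer:
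\begin{align}
c_1(V_y)&=p_!\,y+c_1(\lambda\otimes\C),\label{c1}\\
c_2(V_{y+y'})&=c_2(V_y)+c_2(V_{y'})+p_!(y\cup\iota^*y').\label{c2}
\end{align}

Let $f$ be a Torelli homeomorphism of $E$. It has exactly one lift $\tilde f$ acting trivially on $\Lambda$. Take $T=T_f$, and let $\tilde T$ be the mapping torus of $\tilde f$. The Wang sequence gives $H^2(\tilde T;\Z)=\Lambda$.

\begin{definition}
For $y\in\Lambda$, we set
\[
q_f(y)=\langle x\cup c_2(V_y),[T_f]\rangle\in\Z/2 .
\]
\end{definition}

Since $x\cup p_!(\,\cdot\,)=0$, formula \eqref{c2} shows that $q_f$ is linear. It is $\iota$-invariant because $V_{\iota y}\cong V_y$. By unimodularity we regard it as an element of
\[
(\Lambda/2\Lambda)^\iota\cong(\Z/2)^{12}.
\]
A homotopy between Torelli homeomorphisms lifts to an equivariant homotopy between their preferred lifts, so $q_f$ depends only on the homotopy class. The bundles $V_y$ extend over the usual pair-of-pants bordism between $T_{fg}$ and $T_f\sqcup T_g$. Hence we obtain a homomorphism
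\[
q\colon\mathcal T\to(\Lambda/2\Lambda)^\iota .
\]

\begin{proposition}\label{qtwist}
For a projective twist $\tau$, we have $q_{\tau^2}(y)\equiv y\cdot S\pmod 2$.
\end{proposition}
\begin{proof}
The preferred lift of $\tau^2$ is the monodromy of the family $\{Q_{s^2}\}$, where $s$ ranges over a small disc $\Delta$. Glue this family to $(X\setminus Q)\times\Delta$, where $Q\subset X$ is the embedded copy of $Q_s$. The result is a $6$-dimensional space $\mathcal X$ with boundary $\tilde T$ and one ordinary double point. The involution $\iota$ acts freely away from that point.

A small resolution of $\mathcal X$ is a smooth $X$-bundle over $\Delta$, and its exceptional curve has class $\pm S$ \cite{Ati}. So $y$ extends over the complement of the double point. On the link $K$ of that point it restricts to $(y\cdot S)\ell$, where $\ell$ generates $H^2(K;\Z)\cong\Z$. By bordism invariance and linearity, it remains to show
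\[
\langle x\cup c_2(V_\ell),[K/\iota]\rangle=1 .
\]

Identify the cone $z_1^2+z_2^2+z_3^2=s^2$ with the cone of decomposable tensors $\alpha\otimes\beta\in\C^2\otimes\C^2$, taking $z$ as the symmetric part and $s$ as the skew part. Then $\iota(\alpha\otimes\beta)=-\beta\otimes\alpha$. The link $K$ is a circle bundle over $\mathbb P^1\times\mathbb P^1$, with projection $([\alpha],[\beta])$. Up to sign, $\ell$ is dual to the submanifold $\{[\alpha]=[\alpha_0]\}$. Thus $V_\ell$ has a transverse section whose zero set is the image of $\{[\alpha]=[\beta]=[\alpha_0]\}$. This set is the circle $\{e^{i\theta}\alpha_0\otimes\alpha_0\}$, on which $\iota$ acts by $-1$. So $x$ is nonzero on its image.
\end{proof}

\subsection{The fourth power of a projective twist}
The invariant $q$ vanishes on $\tau^4$. To detect this class we keep track of a framing on the zero set of a section of $V_u$.

Let $Z$ be a closed oriented $1$-manifold with a real line bundle $\lambda$ and a spin structure on $TZ\oplus\lambda\oplus\lambda$. Give each component of $Z$ the bounding spin structure. We then get a spin structure on $\lambda\oplus\lambda$, that is, a flat square root of $\lambda\otimes\C$. Let
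\[
\hol(Z)\in\{\pm1,\pm i\}
\]
be the product of its holonomies over the components. By construction $\hol(Z)^2=(-1)^{\langle w_1(\lambda),[Z]\rangle}$. Suppose that $Z$ bounds a surface over which all the data extend. The bounding spin structures extend over that surface, so the flat square root extends too, and $\hol(Z)=1$.

\begin{proposition}\label{fourth}
The diffeomorphism $\tau^4$ is not homotopic to the identity.
\end{proposition}
\begin{proof}
Put $T=T_{\tau^2}$ and $V=V_u$. We first check that $V$ is spin. We have $p^*c_1(V)=u+\iota u=0$. The Cartan--Leray spectral sequence shows that the kernel of $p^*$ on $H^2(T;\Z)$ is $\{0,c_1(\lambda\otimes\C)\}$. These two classes are distinguished by their values modulo $2$ on $P$, which lies in a fiber. By \eqref{c1} and \eqref{odd},
\[
\langle c_1(V),[P]\rangle\equiv u\cdot S+1\equiv0\pmod2 .
\]
So $c_1(V)=0$. Also $\eps(\tau^2)=0$, so $TT\oplus\lambda\oplus\lambda$ is spin. Fix spin structures on both bundles.

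Let $Z\subset T$ be the zero set of a transverse section of $V$. Its normal bundle is $V$, so $TZ\oplus\lambda\oplus\lambda$ inherits a spin structure. By Proposition \ref{qtwist} and \eqref{odd},
\[
\langle x,[Z]\rangle=q_{\tau^2}(u)=1,\qquad
\langle t,[Z]\rangle\equiv\langle c_2(V),[E]\rangle=\tfrac12\,u\cdot\iota u=0 .
\]

The mapping torus $T_{\tau^4}$ is the pullback of $T$ along the double cover of the circle, and its bundle $V_u$ is the pullback of $V$. Pull back the section and the spin structures, and let $Z'$ be the new zero set. A component $C$ of $Z$ with $\langle t,[C]\rangle=0$ is covered by two copies of itself. It contributes $\hol(C)^2$ to $\hol(Z')$. If $\langle t,[C]\rangle=1$, the preimage of $C$ is connected, and the bounding spin structure pulls back to the nonbounding one. In that case the contribution is $-\hol(C)^2$. Therefore
\[
\hol(Z')=(-1)^{\langle t,[Z]\rangle}\hol(Z)^2=-1 .
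\]
Zero sets of different transverse sections are bordant with all their structure. So $V_u$ has no nowhere vanishing section over $T_{\tau^4}$.

If $\tau^4$ were homotopic to the identity, there would be a homotopy equivalence $T_{\tau^4}\simeq E\times S^1$ identifying $V_u$ with the pullback of the bundle $V_u$ on $E$. That bundle has Euler number zero, so it has a nowhere vanishing section. This is a contradiction.
\end{proof}

\section{Smoothing homeomorphisms up to homotopy}
We now prove Theorem \ref{main} and deduce Theorems \ref{torelli} and \ref{nonsmooth}.

\subsection{Proof of the main theorem}
Let $c\colon E\to B$ be the Postnikov $2$-type, regarded as an inclusion. The pair $(B,E)$ is $3$-connected, and the universal cover $\tilde B$ is a $K(\Lambda,2)$. For $\alpha\in\pi_4(E)=\pi_4(X)$, the \emph{pinch map} is the composite
\[
\phi_E(\alpha)\colon E\to E\vee S^4\xrightarrow{\ \id\vee\alpha\ }E .
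\]
We define $\phi_X(\alpha)$ in the same way.

\begin{lemma}\label{pinch}
A Torelli homeomorphism $f$ with $q_f=0$ is homotopic to a pinch map.
\end{lemma}
\begin{proof}
After an isotopy, $\tilde f$ fixes a base point. The maps $c$ and $cf$ agree on $\pi_1$ and $\pi_2$, so their difference class lies in $H^2(\pi;\Lambda)$. This group vanishes, since $\Lambda$ is a sum of free modules and sign modules. Choose a based homotopy $H\colon E\times[0,1]\to B$ between them. It descends to a map $T_f\to B$, under which the bundles $V_y$ on $B$ pull back to those on $T_f$.

Put $A=\pi_4(B,E)=H_4(\tilde B,X)$. The first obstruction to deforming $H$ into $E$, relative to the ends, is a class
\[
\theta\in H^4(E\times[0,1],E\times\{0,1\};A)\cong H_1(\pi;A).
\]
If $\theta=0$, then $f$ is homotopic to the identity on the $3$-skeleton, for a cell structure with one $4$-cell. In that case $f$ is homotopic to a pinch map. So we compute $\theta$.

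The module $A$ is free as an abelian group. Its dual is
\[
H^4(\tilde B,X)=\ker\bigl(\mathrm{Sym}^2\Lambda\to H^4(X)=\Z\bigr).
\]
Consider the quadratic monomials in the basis $u,v,y_i,\iota y_i$. The involution fixes $u^2$, $v^2$, $uv$ and the ten monomials $y_i\,\iota y_i$, and it exchanges the others in pairs, up to sign. The monomial $uv$ maps to $1$, and the other twelve fixed monomials map to $0$. So the elements $m-\langle m,[X]\rangle uv$, for monomials $m\ne uv$, form a basis of the kernel. It follows that $A$ is the sum of a trivial module $\Z^{12}$ and a free $\Z[\pi]$-module. Hence $H_1(\pi;A)\cong(\Z/2)^{12}$. Its coordinates are induced by the invariant functionals
\[
\psi_y=y\cup\iota y\in\mathrm{Hom}_\pi(A,\Z)=H^4(B,E;\Z),\qquad y\in\{u,v,y_1,\dots,y_{10}\}.
\]

For these $y$, the class $c_2(V_y)\in H^4(B;\Z)$ vanishes on $E$, because $y\cdot\iota y=0$. So it lifts to $H^4(B,E;\Z)$. The lift pulls back to $y\cup\iota y$ on $\tilde B$, and is therefore equal to $\psi_y$. The coordinate of $\theta$ given by $\psi_y$ is
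\[
H^*\psi_y\in H^4(E\times[0,1],E\times\{0,1\};\Z)\cong H_1(E;\Z)=\Z/2 .
\]
Its image in $H_1(T_f;\Z)$ is Poincar\'e dual to $c_2(V_y)$. Evaluating $x$ shows that this coordinate is $q_f(y)=0$.
\end{proof}

\begin{lemma}\label{two}
At most two homotopy classes of pinch maps of $E$ contain a homeomorphism.
\end{lemma}
\begin{proof}
We use two known facts. Here $\eta^2$ is the generator of $\pi_4(S^2)$.
\begin{itemize}
\item Since $X$ is simply connected and spin, the homotopy classes of self-equivalences of $X$ that act trivially on homology form a group isomorphic to $\Lambda/2\Lambda$. The element $a$ corresponds to $\phi_X(a\circ\eta^2)$, and $\phi_X$ is a homomorphism from $\pi_4(X)$ onto this group \cite{CH}.
\item For $a\in\pi_2(E)$, the normal invariant of $\phi_E(a\circ\eta^2)$ in $H^2(E;\Z/2)$ is $1+w_2(a)$ times the Poincar\'e dual of the image of $a$ in $H_2(E;\Z/2)$ \cite[Theorem 18]{KT}. In our case $w_2(a)=0$.
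\end{itemize}

We first carry the relations among pinch maps from $X$ to $E$. Let $\mathcal L(E)$ be the set of homotopy classes of lifts of $c\colon E\to B$ through $c$, where $c$ is replaced by a fibration. Define $\mathcal L(X)$ similarly from $X\to\tilde B$. These are sets of classes of sections of a fibration over $E$ and of its pullback to $X$. The identity gives a preferred section.

The fiber $F$ is $2$-connected, so $F\to\Omega^\infty\Sigma^\infty F$ is $5$-connected. The bases have dimension $4$, so we may stabilize fiberwise without changing either set. Thus both sets are abelian groups, and summation over the two sheets gives an $\iota$-invariant homomorphism $\mathcal L(X)\to\mathcal L(E)$. Inserting an element of $\pi_4(F)=\pi_4(X)$ in a small ball gives homomorphisms from $\pi_4(X)$ to both groups. They are compatible with summation, and the corresponding self-maps are the pinch maps.

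Since $\pi_1\mathrm{Map}(X,\tilde B)=H^1(X;\Lambda)=0$, the set $\mathcal L(X)$ injects into $[X,X]$. By the first fact, the image of $\pi_4(X)$ in $\mathcal L(X)$ is then $\Lambda/2\Lambda$. Hence every pinch map of $E$ is homotopic to some $\phi_E(a\circ\eta^2)$, and the homotopy class of this map depends only on the class of $a$ in the coinvariants $H_0(\pi;\Lambda/2\Lambda)$.

If $\phi_E(a\circ\eta^2)$ is homotopic to a homeomorphism, its normal invariant vanishes. By the second fact, $a$ maps to zero in $H_2(E;\Z/2)$. The Cartan--Leray spectral sequence gives an exact sequence
\[
\Z/2=H_3(\pi;\Z/2)\to H_0(\pi;\Lambda/2\Lambda)\to H_2(E;\Z/2).
\]
So there are at most two possibilities for the class of $a$.
\end{proof}

\begin{lemma}\label{example}
There is a Torelli homeomorphism $f_0$ of $E$ with $\eps(f_0)=1$.
\end{lemma}
\begin{proof}
A hyperbolic pair in the first copy of $\Lambda_0$ spans a free hyperbolic summand of $\pi_2(E)$ over $\Z[\pi]$. The self-intersection invariants of the pair vanish, because for $\pi=\Z/2$ and an oriented manifold they are determined by the equivariant intersection form. Also $w_2$ vanishes on $\pi_2(E)$. By \cite[Theorem 10.3]{FQ}, $E$ is homeomorphic to $E'\#(S^2\times S^2)$ for a topological manifold $E'$.

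Take the product of reflections of the two factors of $S^2\times S^2$, and isotope it to be the identity on a ball. Extend it by the identity to a homeomorphism $g$ of $E$. One lift of $g$ acts as $-1$ on the homology of the two lifted summands and trivially on the orthogonal complement. So $o_+(g)=o_-(g)=1$. On the other hand, $\eps(g)=0$ by Lemma \ref{loop}.

By Proposition \ref{realize}, some diffeomorphism $d$ has a lift with the same action on $\Lambda$. Proposition \ref{constraint} gives $\eps(d)=1$. Then $f_0=d^{-1}g$ is as required.
\end{proof}

\begin{proposition}\label{structure}
The kernel of $q$ is $\{1,[\tau^4]\}$, and $|\mathcal T|=2^{13}$. The kernel of $\eps$ on $\mathcal T$ has index two and is generated by squares of projective twists.
\end{proposition}
\begin{proof}
By Lemmas \ref{pinch} and \ref{two}, $\ker q$ has at most two elements. It contains $[\tau^4]$, which is nontrivial by Proposition \ref{fourth}. This proves the first claim and gives $|\mathcal T|\le2^{13}$.

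Let $\mathcal D\subset\mathcal T$ be generated by all squares of projective twists. For $m$ in the summand $\Lambda_0(2)$ of $\Lambda^-$, consider the Eichler transformation
\[
g_m(z)=z+(z\cdot u)m-(z\cdot m)u-\tfrac12(m\cdot m)(z\cdot u)u .
\]
It is an isometry of $\Lambda$ that commutes with $\iota$. Scaling $m$ joins it to the identity through real isometries commuting with $\iota$, so $o_\pm(g_m)=0$. By Proposition \ref{realize} it is induced by a diffeomorphism. Conjugating $\tau$ by this diffeomorphism gives a projective twist with class $g_m(S)$.

The numbers $S\cdot m$ and $\frac12m\cdot m$ are even, and $S\cdot u$ is odd. Therefore $g_m(S)\equiv S+m\pmod{2\Lambda}$. The classes $m$ span a subspace of $\Lambda/2\Lambda$ of dimension $10$, and by \eqref{odd} this subspace does not contain $S$. Proposition \ref{qtwist} now shows that $q(\mathcal D)$ has dimension at least $11$. Since $\mathcal D$ contains $\ker q$, we get $|\mathcal D|\ge2^{12}$.

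The character $\eps$ vanishes on squares, hence on $\mathcal D$. By Lemma \ref{example} it does not vanish on $\mathcal T$. So $|\mathcal T|=2^{13}$ and $\mathcal D=\ker(\eps|_{\mathcal T})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three characters are homotopy invariants, so the condition is necessary by Proposition \ref{constraint}.

Conversely, assume $o_+(f)=o_-(f)=\eps(f)$. A lift of $f$ commutes with $\iota$. By Proposition \ref{realize}, there is a diffeomorphism $d$ with a lift that acts on $\Lambda$ in the same way. Then $d^{-1}f$ is Torelli. By Proposition \ref{constraint},
\[
\eps(d)=o_-(d)=o_-(f)=\eps(f),
\]
so $\eps(d^{-1}f)=0$. By Proposition \ref{structure}, $d^{-1}f$ is homotopic to a product of squares of projective twists. Hence $f$ is homotopic to a diffeomorphism.
\end{proof}

\subsection{Torelli homeomorphisms}
For a Torelli homeomorphism $o_\pm=0$, so the condition in Theorem \ref{main} becomes $\eps=0$.

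\begin{proof}[Proof of Theorem \ref{torelli}]
By Proposition \ref{structure}, $[\tau^4]$ has order two, which gives (1). Part (2) follows from the same proposition and Theorem \ref{main}. Part (3) follows from Lemma \ref{loop} and Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsmooth}]
The homeomorphism $f_0=d^{-1}g$ of Lemma \ref{example} has $\eps(f_0)=1$, so it is not homotopic to a diffeomorphism. The map $g$ has compact support in a simply connected open set $W\subset E$, namely a punctured copy of $S^2\times S^2$. Its Casson--Sullivan invariant in $H^3(E;\Z/2)$ therefore comes from
\[
H^3_c(W;\Z/2)\cong H_1(W;\Z/2)=0 .
\]
Composing with the diffeomorphism $d^{-1}$ preserves the vanishing of this invariant.
\end{proof}

\end{document}
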